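\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title{Symmetry and uniqueness of ground states of attractive Gross-Pitaevskii equations with single-well potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the attractive Gross-Pitaevskii (GP) equation in a trap with a single well, meaning that the sublevel sets of the potential are convex. We prove that symmetry is never broken in such a trap: every positive solution is invariant under every isometry of the potential. This covers rotations and central symmetry in the absence of any reflection, where moving planes do not apply. It holds in all dimensions and for all integer powers. The linearized operator is moreover nonnegative on symmetry-breaking perturbations. As an application, we show that in every locally H\"older continuous planar single well with a nontrivial rotational symmetry, the ground state is unique near the critical interaction strength $a^*$. No homogeneity or nondegeneracy is assumed, and the well may have a flat bottom.
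\end{abstract}

\section{Introduction}

Stationary states of a planar Bose-Einstein condensate with attractive interactions are described by the Gross-Pitaevskii (GP) equation
\begin{equation}\label{GP}
-\Delta u+V(x)u=\mu u+u^3,\qquad x\in\R^2.
\end{equation}
Here $V\ge0$ is a trapping potential and $\mu$ is the chemical potential. Let $\h=\{u\in H^1:\int Vu^2<\infty\}$. The ground states at interaction strength $a>0$ are the minimizers of
\begin{equation}\label{ea}
e(a)=\inf\Big\{\int_{\R^2}\Big(|\nabla u|^2+Vu^2-\frac a2u^4\Big)dx:\ u\in\h,\ \|u\|_2=1\Big\}.
\end{equation}
If $u_a\ge0$ is a minimizer, then $\sqrt a\,u_a$ is a positive solution of (\ref{GP}) for some $\mu=\mu_a$. Minimizers exist exactly when $a<a^*=\|Q\|_2^2$, where $Q$ is the positive radial solution of $-\Delta Q+Q=Q^3$ in $H^1(\R^2)$; see \cite{GS,K}.

When $V$ has several wells, ground states may lose the symmetry of the trap \cite{GS,KKP}. Guo, Wang, Zeng and Zhou \cite{GWZZ} proved that if $V$ vanishes on finitely many domains, then the minimizers concentrate, as $a\nearrow a^*$, at the center of a largest inscribed disc. This forces symmetry breaking in an annular well, for instance. They also showed that for radial nondecreasing $V$ the minimizer is radial, and is unique for almost every $a$.

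It is natural to ask what happens between these two situations: \emph{can a single well break symmetry?} By a single well in $\R^N$ we mean a potential satisfying
\begin{itemize}
\item[$(S)$] $V:\R^N\to[0,\infty)$ is locally bounded, and all the sets $K_r=\{V\le r\}$ are compact and convex.
\end{itemize}
Radial nondecreasing traps and convex traps are examples. Let $G$ be the group of isometries $\sigma$ with $V\circ\sigma=V$. It fixes the barycenter of $K_r$ for large $r$. We take such a point as the origin, so that $G$ is a closed subgroup of $O(N)$.

The method of moving planes \cite{GNN,LN} treats the reflections in $G$. It says nothing about the other symmetries when $G$ contains no reflection, as for a well shaped like a general parallelogram. Our first theorem covers the whole group. We state it for
\begin{equation}\label{eq}
-\Delta u+V(x)u=\mu u+u^p,\qquad x\in\R^N.
\end{equation}
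A \emph{positive solution} is a weak solution $0<u\in\h\cap L^\infty$. Boundedness is automatic for Sobolev subcritical $p$, and in particular for (\ref{GP}).

\begin{thm}\label{thm1}
Let $N\ge1$, let $p\ge2$ be an integer, and let $V$ satisfy $(S)$. Then every positive solution $u$ of (\ref{eq}), for any $\mu\in\R$, satisfies
\begin{itemize}
\item[\rm(i)] $u\circ\sigma=u$ for all $\sigma\in G$;
\item[\rm(ii)] $u(y)\ge u(x)$ whenever $y$ lies in the convex hull of the orbit $Gx$.
\end{itemize}
\end{thm}

Nothing is assumed about the energy or the Morse index of $u$. If the origin is the only fixed point of $G$, it is the barycenter of every orbit, and (ii) shows that $u$ is nonincreasing along rays. In particular:

\begin{cor}\label{cor}
Let $N=2$ and let $V$ satisfy $(S)$. For every $a\in(0,a^*)$, all nonnegative minimizers of (\ref{ea}) are $G$-invariant. If $G$ contains a nontrivial rotation, they are nonincreasing along rays and attain their maximum at the origin.
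\end{cor}

For example, let $V=\operatorname{dist}(\cdot,\Omega)^2$, where $\Omega$ is a parallelogram which is neither a rhombus nor a rectangle. The centers of the largest inscribed discs fill a segment, and \cite[Theorem 1.3]{GWZZ} does not choose among them. By Corollary \ref{cor}, the peak is at the midpoint for every $a$.

Convexity in $(S)$ cannot be weakened to star-shapedness. Let $\Omega$ be the union of the unit discs centered at $(\pm\frac9{10},0)$, let $\|\cdot\|_\Omega$ be its gauge, and put $V=(\|x\|_\Omega-1)_+$. This potential is even and nondecreasing along rays. By \cite[Theorem 1.3]{GWZZ}, the minimizers concentrate at one of the two centers, so they are not even for $a$ near $a^*$.

Our second theorem says that there is no symmetry-breaking instability at the linear level either. Below, $d\sigma$ is the Haar probability measure of $G$.

\begin{thm}\label{thm2}
Under the assumptions of Theorem \ref{thm1}, if $\phi\in\h$ and $\int_G\phi\circ\sigma\,d\sigma=0$, then
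\[
\int_{\R^N}\Big(|\nabla\phi|^2+(V-\mu-pu^{p-1})\phi^2\Big)dx\ge0 .
\]
\end{thm}

We next turn to uniqueness. Guo, Lin and Wei \cite{GLW} proved that the minimizer is unique near $a^*$ if the trap is homogeneous and $y\mapsto\int V(x+y)Q^2dx$ has a unique critical point, which is nondegenerate. Concentrating solutions for a class of potentials with non-isolated critical points are studied in \cite{LPY}. Bai \cite{Bai} recently obtained uniqueness for all $a<a^*$ in the radial harmonic and quartic traps. These results use the precise form of $V$ near its bottom, and they do not cover the flat wells of \cite{GWZZ}. Theorems \ref{thm1} and \ref{thm2} allow us to dispense with this information.

\begin{thm}\label{thm3}
Let $V\in C^\alpha_{loc}(\R^2)$, $0<\alpha<1$, satisfy $(S)$, and suppose that $G$ contains a nontrivial rotation (for instance, that $V$ is even). Then there are $\lambda_0>0$ and $a_0<a^*$ such that
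\begin{itemize}
\item[\rm(i)] for each $\lambda>\lambda_0$, equation (\ref{GP}) with $\mu=-\lambda$ has exactly one positive solution $u_\lambda$;
\item[\rm(ii)] $M(\lambda)=\|u_\lambda\|_2^2$ satisfies $M'>0$ on $(\lambda_0,\infty)$, and $M(\lambda)\to a^*$ as $\lambda\to\infty$;
\item[\rm(iii)] $e(a)$ has exactly one nonnegative minimizer for every $a\in(a_0,a^*)$.
\end{itemize}
\end{thm}

Part (i) concerns all positive solutions, without an energy bound or a concentration hypothesis. Two questions are not settled here. We do not prove uniqueness on the whole interval $(0,a^*)$, and our proof of Theorem \ref{thm1} needs $p$ to be an integer.

The proof of Theorem \ref{thm1} is probabilistic. A positive solution defines a random map from the $(p+1)$-regular tree to $\R^N$, whose value at each vertex has density proportional to $u^{p+1}$. We attach labels to the edges so that, given the labels, the interaction is log-concave and $G$-invariant. We then compare the map with its image under $\sigma$ by Dobrushin's method. Without a trap, the influence coefficients at each vertex would sum to exactly one. The trap lowers the sum, though not uniformly, and a mass transport argument shows that this suffices.

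Finally, we mention the closest earlier work. The correspondence between equations $u=k*u^p$ and Gibbs measures on trees is the theory of boundary laws \cite{Z}; see also \cite{AM}. The use of branching Brownian motion for polynomial nonlinearities is classical \cite{Mc}. Conditioning on mixture variables to recover convexity is familiar for gradient interface models \cite{BK,BCS}, as is the derivation of uniqueness from convexity and stationarity \cite{FS,CK}. We use F\"ollmer's form \cite{Fo} of Dobrushin's comparison \cite{Do}, and the simplest case of the mass transport principle \cite[Chapter 8]{LP}. The last step in Theorem \ref{thm1}(ii) is in the spirit of \cite{Mu}. For the Lane-Emden equation in convex planar domains, symmetry follows from the recent uniqueness theorems \cite{BCDT,CLPZZ}, which involve no potential.

Section 2 contains the proof of Theorem \ref{thm1}, and Section 3 that of Theorem \ref{thm2}. In Section 4 we classify the positive solutions for large $-\mu$ and prove Theorem \ref{thm3}.

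\section{Symmetry of the positive solutions of (\ref{eq})}

In this section and the next, $u$ is a fixed positive solution of (\ref{eq}). By elliptic regularity and comparison, $u$ is continuous and decays exponentially. Let $H=-\Delta+V$, with first eigenvalue $\mu_1$. Testing (\ref{eq}) with the first eigenfunction gives $\mu<\mu_1$. Hence
\begin{equation}\label{res}
u=(H-\mu)^{-1}u^p=\int_0^\infty e^{\mu t}e^{-tH}u^p\,dt .
\end{equation}

We call $f\ge0$ \emph{$\beta$-log-concave} if $e^{\beta|x|^2/2}f(x)$ is log-concave. By Pr\'ekopa's theorem \cite{Pr}, marginals of log-concave functions are log-concave. For independent standard normal variables $\xi,\xi'$, put
\[
\vartheta(D)=\tfrac12\,\E\min\{|\xi-\xi'|,D\}^2 .
\]
Then $\vartheta(D)<1$ for $D<\infty$, and $\vartheta(\infty)=1$.

\begin{lem}\label{cov}
Let $\nu$ be a probability measure with a $\beta$-log-concave density, $\beta>0$, whose support has diameter at most $D\le\infty$. Then, for Lipschitz $f$ and $g$,
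\[
|\Cov_\nu(f,g)|\le\vartheta(D\sqrt\beta)\,\beta^{-1}\Lip(f)\Lip(g).
\]
\end{lem}

\noindent\textbf{Proof.} By Cauchy-Schwarz and scaling, we may assume $f=g$ and $\beta=\Lip(f)=1$. The isoperimetric inequality of Bakry and Ledoux \cite{BL} states that $\Phi^{-1}(\nu(A+B_r))\ge\Phi^{-1}(\nu(A))+r$, where $\Phi$ is the normal distribution function. Applied to the sublevel sets of $f$, it shows that $f$ has the law of $\tau(\xi)$ for a nondecreasing $1$-Lipschitz function $\tau$. The oscillation of $\tau$ is at most $D$. Thus $\operatorname{Var}_\nu f=\frac12\E(\tau(\xi)-\tau(\xi'))^2\le\vartheta(D)$. \qed

\medskip
We now decompose the kernel in (\ref{res}). A \emph{label} is a pair $\ell=(t,\Pi)$, where $t>0$ and $\Pi\subset(0,t)\times(0,\infty)$ is a set of \emph{marks}. Labels carry the measure
\[
\mathsf n(d\ell)=e^{\mu t}\,dt\,\mathrm{Poi}_t(d\Pi),
\]
where $\mathrm{Poi}_t$ is the law of the Poisson process of unit intensity on $(0,t)\times(0,\infty)$. For almost every label, $\Pi$ is nonempty, no two marks share a coordinate, and only finitely many marks $(s,r)$ have $r$ below any given level.

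Let $g_t(x)=(4\pi t)^{-N/2}e^{-|x|^2/4t}$, and let $\mathsf W_t^{x,y}$ be the law of the corresponding Brownian bridge $\omega$ from $x$ to $y$. Define
\[
k_\ell(x,y)=g_t(x-y)\,\mathsf W_t^{x,y}\big(\omega_s\in K_r\text{ for all }(s,r)\in\Pi\big).
\]
A fixed path satisfies all the constraints exactly when $\Pi$ misses $\{(s,r):r<V(\omega_s)\}$. This has probability $\exp(-\int_0^tV(\omega_s)ds)$. The Feynman-Kac formula therefore turns (\ref{res}) into
\begin{equation}\label{mix}
u(x)=\iint k_\ell(x,y)\,u(y)^p\,dy\,\mathsf n(d\ell)\qquad\text{for a.e. }x .
\end{equation}

If $K_r$ has empty interior for some mark $(s,r)$, then $k_\ell\equiv0$, and we discard such labels. The reversal $\ell\mapsto\bar\ell$, which replaces $s$ by $t-s$, preserves $\mathsf n$. Moreover
\begin{equation}\label{inv}
k_{\bar\ell}(x,y)=k_\ell(y,x),\qquad k_\ell(\sigma x,\sigma y)=k_\ell(x,y)\quad(\sigma\in G).
\end{equation}

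\begin{lem}\label{ker}
The function $k_\ell(x,y)/g_t(x-y)$ is positive and log-concave in $(x,y)$. There is a measurable $\kappa_\ell\in[0,1)$ such that
\begin{equation}\label{cross}
\Big|\log\frac{k_\ell(x,y)\,k_\ell(x',y')}{k_\ell(x,y')\,k_\ell(x',y)}\Big|\le\frac{\kappa_\ell}{2t}\,|x-x'|\,|y-y'| .
\end{equation}
\end{lem}

\noindent\textbf{Proof.} Choose $L$ with $x,y\in\operatorname{int}K_L$. Join $x$ to $y$ by a polygonal path whose corners are interior points of $K_r$, visited at time $s$, for the finitely many marks $(s,r)$ with $r\le L$. This path lies in $\operatorname{int}K_L$, so all uniformly close paths satisfy every constraint. Hence $k_\ell>0$.

Write $\omega_s=(1-\frac st)x+\frac sty+b_s$, where $b$ is a bridge from $0$ to $0$. For finitely many marks, log-concavity follows from Pr\'ekopa's theorem. The general case is a decreasing limit.

To prove (\ref{cross}), split the label at a mark $(s,r)$. By the Markov property,
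\[
k_\ell(x,y)=\int_{K_r}k_1(x,z)\,k_2(z,y)\,dz,
\]
where $k_1,k_2$ belong to labels of durations $t_1=s$ and $t_2=t-s$. Suppose that $k_1$ and $k_2$ satisfy (\ref{cross}) with $\kappa=1$. Then
\[
f=\log\frac{k_1(x,\cdot)}{k_1(x',\cdot)},\qquad g=\log\frac{k_2(\cdot,y)}{k_2(\cdot,y')}
\]
have Lipschitz constants at most $|x-x'|/2t_1$ and $|y-y'|/2t_2$. For $a,b\in[0,1]$, let $\nu_{a,b}$ be the probability measure proportional to
\[
\mathbf 1_{K_r}(z)\,k_1(x',z)\,k_2(z,y')\,e^{af(z)+bg(z)}dz .
\]
This density is $\mathbf 1_{K_r}$ times two geometric means of kernels. It is therefore $\beta$-log-concave with $\beta=\frac1{2t_1}+\frac1{2t_2}=\frac t{2t_1t_2}$. Differentiating the logarithm of the normalizing constant in $a$ and $b$, we see that the logarithm in (\ref{cross}) equals $\int_0^1\!\int_0^1\Cov_{\nu_{a,b}}(f,g)\,da\,db$. Lemma \ref{cov} gives (\ref{cross}) with
\begin{equation}\label{kap}
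\kappa=\vartheta\big(\sqrt\beta\,\operatorname{diam}K_r\big)<1 .
\end{equation}

With no marks, (\ref{cross}) holds with $\kappa=1$ by direct computation. By induction it holds with $\kappa=1$ for finitely many marks, and by passing to the limit for infinitely many. One more splitting, at the mark with the smallest $r$, gives (\ref{kap}). \qed

\medskip
Let $\T$ be the tree in which every vertex has $p+1$ neighbors. Fix a root $o$ and write $|i|$ for the distance from $o$ to $i$. We construct random points $X_i\in\R^N$ and labels $\ell_{ij}=(t_{ij},\Pi_{ij})$ for $i\sim j$.

The point $X_o$ has density $Z^{-1}u^{p+1}$, where $Z=\int u^{p+1}$. Given $X_i=x$, the pairs $(\ell_{ij},X_j)$ attached to the children $j$ of $i$ are drawn independently from
\[
u(x)^{-1}k_\ell(x,y)\,u(y)^p\,\mathsf n(d\ell)\,dy .
\]
This is a probability measure by (\ref{mix}). We set $\ell_{ji}=\bar\ell_{ij}$ and abbreviate
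\[
k_{ij}=k_{\ell_{ij}},\qquad\kappa_{ij}=\kappa_{\ell_{ij}},\qquad c_{ij}=\frac1{2t_{ij}},\qquad c_i=\sum_{j\sim i}c_{ij}.
\]
Let $T_i$ be the sum of the durations along the path from $o$ to $i$, and put $Y=p^2\sum_{|i|=3}T_i^{-1}$.

\begin{lem}\label{tree}
\begin{itemize}
\item[\rm(i)] The law of $(X,\ell)$ is invariant under all automorphisms of $\T$.
\item[\rm(ii)] Let $B\subset\T$ be finite. Given all labels and all $X_j$ with $j\notin B$, the density of $(X_i)_{i\in B}$ is proportional to $\prod k_{ij}(x_i,x_j)$, the product being over the edges which meet $B$.
\item[\rm(iii)] $|X_i|$ and $t_{ij}$ have finite moments of all orders, and $\E Y^2<\infty$.
\end{itemize}
\end{lem}

\noindent\textbf{Proof.} On a finite subtree $A\ni o$, the joint density of points and labels is
\[
Z^{-1}\prod_{\text{edges }ij\text{ of }A}k_{ij}(x_i,x_j)\ \prod_{i\in A}u(x_i)^{p+1-\deg_Ai}.
\]
By (\ref{inv}), this does not depend on the root or on the orientation of the edges, which gives (i). If $A$ contains $B$ and its neighbors, no factor $u(x_i)$ with $i\in B$ occurs. Letting $A\uparrow\T$ gives (ii).

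The moments of $|X_i|$ are finite because $u$ decays exponentially. The density of $t_{ij}$ is $Z^{-1}e^{\mu t}\int u^pe^{-tH}u^p\le Ce^{-(\mu_1-\mu)t}$. Finally, (\ref{res}) implies $e^{\mu t}e^{-tH}u\le u$. So at each step of the construction, the conditional density of the new duration is
\[
u(x)^{-1}e^{\mu t}(e^{-tH}u^p)(x)\le\|u\|_\infty^{p-1}.
\]
Three consecutive durations thus have a bounded joint density. Since $(t_1+t_2+t_3)^{-2}$ is integrable near the origin of $(0,\infty)^3$, we get $\E Y^2<\infty$. \qed

\medskip
The next two lemmas hold for fixed labels. A \emph{test function} is a bounded Lipschitz function $F$ on $(\R^N)^\T$ depending on finitely many coordinates. Let $\delta_i(F)$ be its Lipschitz constant in $x_i$. Let $\gamma_iF$ be its average in $x_i$ against the probability density proportional to $\prod_{j\sim i}k_{ij}(\cdot,x_j)$.

Following \cite{Fo}, we call $h:\T\to[0,\infty)$ an \emph{estimate} for two probability measures $\mathbf P,\mathbf P'$ on $(\R^N)^\T$ if
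\[
|\mathbf PF-\mathbf P'F|\le\sum_ih(i)\,\delta_i(F)\qquad\text{for all test functions }F.
\]
Put $(\mathcal Ch)(i)=c_i^{-1}\sum_{j\sim i}\kappa_{ij}c_{ij}h(j)$.

\begin{lem}\label{dob}
Let $B\subset\T$, and let $\mathbf P,\mathbf P'$ be invariant under $\gamma_i$ for all $i\in B$. Starting from an estimate $h_0$, set $h_{n+1}=\min\{h_n,\mathcal Ch_n\}$ on $B$ and $h_{n+1}=h_n$ off $B$. Then $h=\lim h_n$ is an estimate, and $h\le\mathcal Ch$ on $B$.
\end{lem}

\noindent\textbf{Proof.} The density $\nu_0$ defining $\gamma_i$ is $c_i$-log-concave. Moving a neighbor $x_j$ to $x_j'$ multiplies it by $e^g$, up to normalization, where $\Lip(g)\le\kappa_{ij}c_{ij}|x_j-x_j'|$ by (\ref{cross}). The measures $\nu_s\propto e^{sg}\nu_0$, $0\le s\le1$, are also $c_i$-log-concave, and $\frac d{ds}\int f\,d\nu_s=\Cov_{\nu_s}(f,g)$. Lemma \ref{cov} yields
\[
\delta_j(\gamma_iF)\le\delta_j(F)+\frac{\kappa_{ij}c_{ij}}{c_i}\,\delta_i(F)\qquad(j\sim i).
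\]
Also $\delta_i(\gamma_iF)=0$, and the other Lipschitz constants do not increase.

Apply an estimate $h$ to $\gamma_iF$, where $i\in B$. We find that $h$ remains an estimate if the single value $h(i)$ is replaced by $(\mathcal Ch)(i)$, and hence also if it is replaced by the smaller of the two. Starting from $h_n$, make the latter replacement in turn at the finitely many vertices of $B$ on which a given $F$ depends. Since $\mathcal C$ preserves order, this proves the bound for $F$ with $h_{n+1}$. Thus all the $h_n$ are estimates, and both conclusions follow as $n\to\infty$. \qed

\begin{lem}\label{cur}
Let $h\ge0$ and $J_{ij}=c_{ij}(h(j)-h(i))$. If $\sum_{j\sim i}J_{ij}\ge0$ whenever $|i|\in\{1,2\}$, then
\[
\sum_{j\sim o}J_{oj}^+\le Y\max_{|i|=3}h(i).
\]
\end{lem}

\noindent\textbf{Proof.} Suppose that $J=J_{oi_1}>0$. By hypothesis, some child $i_2$ of $i_1$ has $J_{i_1i_2}\ge J/p$. Then some child $i_3$ of $i_2$ has $J_{i_2i_3}\ge J/p^2$. Summing the increments of $h$ gives $h(i_3)\ge2T_{i_3}J/p^2$. Now sum over $i_1$. \qed

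\medskip
\noindent\textbf{Proof of Theorem \ref{thm1}.} Let $\F_m$ be the $\sigma$-field generated by all labels and by the $X_i$ with $|i|\ge m$. Let $\F=\bigcap_m\F_m$; this does not depend on the root. Let $\mathbf P$ be the regular conditional law of $X$ given $\F$. By Lemma \ref{tree}(ii), $\mathbf P$ is almost surely invariant under every $\gamma_i$.

\textbf{(i).} Fix $\sigma\in G$, and let $\mathbf P'$ be the image of $\mathbf P$ under $(x_i)\mapsto(\sigma x_i)$. By (\ref{inv}), it is also invariant under every $\gamma_i$. Since $|x-\sigma x|\le2|x|$, the function
\[
h_0(i)=2\,\E\big[\,|X_i|\,\big|\,\F\big]
\]
is an estimate. Let $h\le h_0$ be given by Lemma \ref{dob} with $B=\T$. The construction commutes with automorphisms, so the law of $(h,\ell)$ is invariant. Also $\E h(i)^2<\infty$.

With $J_{ij}=c_{ij}(h(j)-h(i))$, the inequality $h\le\mathcal Ch$ reads
\begin{equation}\label{div}
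\sum_{j\sim i}J_{ij}\ge\sum_{j\sim i}(1-\kappa_{ij})\,c_{ij}\,h(j)\ge0 .
\end{equation}
Lemma \ref{cur} and Cauchy-Schwarz show that $\E J_{oj}^+<\infty$. Some automorphism exchanges $o$ and $j$, so $J_{oj}$ has the same law as $J_{jo}=-J_{oj}$. Hence $J_{oj}$ is integrable with mean zero. Take expectations in (\ref{div}) at $i=o$. Since $\kappa_{oj}<1$, we get $h(j)=0$ almost surely for $j\sim o$, and then $h\equiv0$ by invariance.

Thus $\mathbf P=\mathbf P'$. Letting $\sigma$ run through a countable dense subset of $G$, we conclude that
\begin{equation}\label{key}
\text{the conditional law $\nu$ of $X_o$ given $\F$ is almost surely $G$-invariant.}
\end{equation}
Since $\E\nu=Z^{-1}u^{p+1}dx$, this proves (i).

\textbf{(ii).} By Lemma \ref{ker}, Lemma \ref{tree}(ii) and Pr\'ekopa's theorem, the law of $X_o$ given $\F_m$ is log-concave. By backward martingale convergence, it tends weakly to $\nu$ almost surely. So $\nu$ is a log-concave measure. The function $x\mapsto\nu(\overline B_\varepsilon(x))$ is therefore log-concave, and it is $G$-invariant by (\ref{key}). Hence $\nu(\overline B_\varepsilon(y))\ge\nu(\overline B_\varepsilon(x))$ for $y$ in the convex hull of $Gx$. Take expectations, divide by $|B_\varepsilon|$ and let $\varepsilon\to0$. \qed

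\section{Nonnegativity of the linearized operator}

We now use (\ref{key}) to show that a symmetry-breaking observable decorrelates along $\T$ at the exponential rate $p^{-n}$. This rate is equivalent to Theorem \ref{thm2}.

Along a ray of $\T$, the points $X_i$ form a stationary Markov chain with transition operator
\[
Pf=u^{-1}(H-\mu)^{-1}(u^pf).
\]
It is a nonnegative self-adjoint contraction for $\langle f,g\rangle=Z^{-1}\int fg\,u^{p+1}$.

\begin{lem}\label{dec}
Let $f$ be bounded and Lipschitz, with $\int_Gf\circ\sigma\,d\sigma=0$. For every $q\ge4$ there is $C$ such that $\langle f,P^nf\rangle\le Cp^{-n+n/q}$ for all $n\ge1$.
\end{lem}

\noindent\textbf{Proof.} Put $\Psi=\sum_{|i|=n}f(X_i)$, so that
\[
\E[f(X_o)\Psi]=(p+1)p^{n-1}\langle f,P^nf\rangle .
\]
Let $m>n+2$ and $B=\{0<|i|<m\}$. Let $\chi_m(x)$ be the conditional expectation of $\Psi$ given $\F_m$ and $X_o=x$, defined for every $x$ by Lemma \ref{tree}(ii). By (\ref{key}), $\E[f(X_o)|\F_m]\to\E[f(X_o)|\F]=0$ boundedly. Therefore
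\begin{equation}\label{c1}
\begin{split}
\E[f(X_o)\Psi]&=\lim_{m\to\infty}\E\Big[\big(f(X_o)-\E[f(X_o)|\F_m]\big)\big(\chi_m(X_o)-\chi_m(0)\big)\Big]\\
&\le2\|f\|_\infty\,\sup_m\E\big[\,|X_o|\Lip(\chi_m)\big].
\end{split}
\end{equation}

We bound $\Lip(\chi_m)$ by applying Lemma \ref{dob} on $B$ to the conditional laws with $X_o=x$ and $X_o=x'$. As initial estimate we take $|x-x'|$ at $o$, zero where $|i|\ge m$, and the sum of the two first moments of $|X_i|$ for $i\in B$. The limit $h$ is subharmonic on $B$ for the conductances $c_{ij}$. By the maximum principle, $h\le|x-x'|\,U$, where $U$ is harmonic on $B$ with $U(o)=1$ and $U(i)=0$ for $|i|\ge m$. Hence
\[
\Lip(\chi_m)\le\Lip(f)\sum_{|i|=n}U(i).
\]

Regard $U$ as a voltage. For $|i|=n$ we have $U(i)=I_iR_i$. Here $I_i\ge0$ is the current entering $i$ from its parent, and $R_i$ is the effective resistance from $i$ to level $m$ through the descendants of $i$. The sum of the $I_i$ is the total current leaving $o$. It is at most $Y$, by Lemma \ref{cur} applied to $1-U$.

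Effective resistance is the least energy of a unit flow (Thomson's principle, \cite[Chapter 2]{LP}). The flow which splits equally at each vertex gives
\[
R_i\le\bar R_i:=\sum_{l\ge1}p^{-2l}\sum_e2t_e,
\]
where $e$ runs over the $p^l$ edges of the $l$-th generation below $i$. By Minkowski's inequality and Lemma \ref{tree}, $\|\bar R_i\|_{L^q}\le C$. Consequently $\|\max_{|i|=n}\bar R_i\|_{L^q}\le Cp^{n/q}$. H\"older's inequality bounds the right side of (\ref{c1}) by
\[
C\,\|X_o\|_{L^4}\,\|Y\|_{L^2}\,\Big\|\max_{|i|=n}\bar R_i\Big\|_{L^4}\le Cp^{n/q},
\]
which proves the lemma. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{thm2}.} Since $q$ is arbitrary in Lemma \ref{dec}, the spectral measure of $P$ at $f$ is supported in $[0,1/p]$. Thus $\langle f,Pf\rangle\le\frac1p\langle f,f\rangle$. By density, this holds for all $f\in L^2(u^{p+1}dx)$ with zero $G$-average. By Theorem \ref{thm1}, we may take $f=\phi/u$. Then Cauchy-Schwarz gives
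\[
\begin{split}
\Big(\int u^{p-1}\phi^2\Big)^2&\le\int\big(|\nabla\phi|^2+(V-\mu)\phi^2\big)\cdot\int u^{p-1}\phi\,(H-\mu)^{-1}(u^{p-1}\phi)\\
&\le\int\big(|\nabla\phi|^2+(V-\mu)\phi^2\big)\cdot\frac1p\int u^{p-1}\phi^2,
\end{split}
\]
and the theorem follows. \qed

\section{Uniqueness under single-well potentials}

In this section $N=2$, $p=3$, and $V$ is as in Theorem \ref{thm3}. We fix a rotation $\sigma\ne I$ in $G$, and ``invariant'' means $G$-invariant. For a positive solution $u$ with $\mu=-\lambda<0$, set $w(x)=\lambda^{-1/2}u(x/\sqrt\lambda)$. Then
\[
-\Delta w+(1+V_\lambda)w=w^3,\qquad V_\lambda(x)=\lambda^{-1}V(x/\sqrt\lambda),
\]
and $V_\lambda\to0$ in $C^\alpha_{loc}$ as $\lambda\to\infty$. By Theorem \ref{thm1}, $w$ is invariant and nonincreasing along rays.

We recall some standard facts \cite{GNN,LN,K,W}. Every positive solution of $-\Delta W+W=W^3$ tending to zero at infinity is a translate of $Q$. The kernel of $L_\infty=-\Delta+1-3Q^2$ is spanned by $\partial_1Q$ and $\partial_2Q$, so it contains no nonzero invariant function. Finally, $Q''(0)<0$, $Q'(r)<0$ for $r>0$, and $Q'/Q\to-1$ at infinity. Fix $R$ such that
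\begin{equation}\label{R}
3Q(R)^2<\tfrac12,\qquad Q(R)+RQ'(R)<0 .
\end{equation}

\begin{lem}\label{blow}
As $\lambda\to\infty$, for any choice of positive solutions, $w\to Q$ in $C^2_{loc}$ and $w\le Ce^{-|x|/2}$.
\end{lem}

\noindent\textbf{Proof.} The maximum of $u$ is at the origin, so the equation gives $u(0)^2\ge\lambda$. Suppose that $u(0)^2/\lambda\to\infty$ along a sequence. Then a subsequence of $u(\cdot/u(0))/u(0)$ converges to a solution of $-\Delta W=W^3$ with $0\le W\le W(0)=1$. This is impossible, since nonnegative superharmonic functions on $\R^2$ are constant. Hence $w$ is bounded. Along subsequences, it converges in $C^2_{loc}$ to an invariant positive solution of $-\Delta W+W=W^3$ with $\max W=W(0)\ge1$.

Let $\phi\in C_c^\infty$ be such that $\phi$ and $\phi\circ\sigma$ have disjoint supports. The function $\phi-\phi\circ\sigma$ has zero $G$-average. Rescaling Theorem \ref{thm2} and passing to the limit gives
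\begin{equation}\label{st}
\int\big(|\nabla\phi|^2+(1-3W^2)\phi^2\big)\ge0 .
\end{equation}
All sufficiently distant translates of a given $\phi$ are admissible here. So if $|y_n|\to\infty$, any local limit $W_\infty$ of $W(\cdot+y_n)$ satisfies (\ref{st}) for all compactly supported $\phi$. Taking $\phi=\zeta W_\infty$ gives
\[
2\int W_\infty^4\zeta^2\le\int W_\infty^2|\nabla\zeta|^2 .
\]
Logarithmic cut-offs $\zeta$ show that $W_\infty=0$. Thus $W$ tends to zero at infinity, and $W=Q$.

By (\ref{R}) and monotonicity along rays, for large $\lambda$ we have
\begin{equation}\label{tail}
3w^2\le\tfrac12\quad\text{on }\{|x|\ge R\}.
\end{equation}
Comparison with $Ce^{-|x|/2}$ on this set finishes the proof. \qed

\begin{lem}\label{br}
For large $\lambda$ there is exactly one positive solution $u_\lambda$, and $\lambda\mapsto u_\lambda\in\h$ is $C^1$. Moreover, $\psi(x)=\sqrt\lambda\,(\partial_\lambda u_\lambda)(x/\sqrt\lambda)$ satisfies
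\[
\psi\to\psi_0:=\tfrac12(Q+x\cdot\nabla Q)\ \text{ in }C^2_{loc},\qquad|\psi|\le Ce^{-|x|/2}.
\]
\end{lem}

\noindent\textbf{Proof.} Suppose that $b_\lambda\to3Q^2$ uniformly. We claim that for large $\lambda$ and invariant $\zeta$ of finite energy,
\begin{equation}\label{inver}
\|\zeta\|_{H^1}\le C\big\|(-\Delta+1+V_\lambda-b_\lambda)\zeta\big\|_2 .
\end{equation}
Otherwise there is a sequence with $\|\zeta\|_{H^1}=1$ along which the norm on the right tends to zero. Every weak limit is an invariant element of $\ker L_\infty$, and so vanishes. Then $1\le\int b_\lambda\zeta^2+o(1)\to0$, a contradiction.

A positive solution exists by minimizing the quadratic form of $H+\lambda$ on $\{\|u\|_4=1\}$, since $\h$ embeds compactly in $L^4$. If $w_1,w_2$ are two rescaled solutions, apply (\ref{inver}) to $w_1-w_2$ with $b_\lambda=w_1^2+w_1w_2+w_2^2$. In view of Lemma \ref{blow}, this proves uniqueness for large $\lambda$.

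Put $L_\lambda=-\Delta+1+V_\lambda-3w^2$. On invariant functions it is Fredholm of index zero, and it is injective by (\ref{inver}). The implicit function theorem, applied to $(H+\lambda)u=u_+^3$, gives a local $C^1$ curve of positive solutions. By uniqueness, this curve is $u_\lambda$.

Differentiating the equation gives $L_\lambda\psi=-w$, while $L_\infty\psi_0=-Q$. By (\ref{inver}), $\psi$ is bounded in $H^1$, and its only possible weak limit is $\psi_0$. Schauder estimates give convergence in $C^2_{loc}$. By (\ref{tail}), $L_\lambda$ satisfies the maximum principle on $\{|x|>R\}$, and $L_\lambda e^{-|x|/2}\ge\frac14e^{-|x|/2}$ there. The bound on $\psi$ follows. \qed

\medskip
For a flat well, $a^*-M(\lambda)$ is very small, and we make no attempt to expand it. Instead we compare masses on each sublevel set of $V$ separately. Define
\[
m_\lambda=-\frac{u_\lambda\;x\cdot\nabla u_\lambda}{M(\lambda)} .
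\]
By Theorem \ref{thm1} and integration by parts, $m_\lambda$ is a probability density. Differentiating the normalized solution and then using a Pohozaev identity is the strategy of \cite{NTV} for the ball.

\begin{lem}\label{mono}
For all large $\lambda$ we have $\frac d{d\lambda}\int_Km_\lambda\,dx>0$, simultaneously for all invariant compact convex sets $K$ with nonempty interior.
\end{lem}

\noindent\textbf{Proof.} Let $\varepsilon=M^{-1}\int w\psi$ and $\eta=2w(\psi-\varepsilon w)$. Then $\int\eta=0$, and $\varepsilon\to0$ because $\int Q\psi_0=0$. A direct computation gives
\[
\partial_\lambda\big(u_\lambda^2/M\big)(x)=M^{-1}\eta(\sqrt\lambda\,x).
\]
The class of sets $K$ is closed under dilations. It therefore suffices to show that $-\int_Kx\cdot\nabla\eta>0$ for all of them.

The barycenter of $K$ is the origin. Let $r_K(\theta)>0$ be the radial function of $K$. In polar coordinates,
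\[
-\int_Kx\cdot\nabla\eta\,dx=\int_0^{2\pi}A(r_K(\theta),\theta)\,d\theta,
\]
where
\[
A(r,\theta)=-\int_0^rs^2\partial_s\eta\,ds=-r^2\eta+2\int_0^rs\,\eta\,ds .
\]

\emph{Small radii.} We have $\eta\to\eta_0=(r^2Q^2)'/2r$ in $C^2_{loc}$. The function $A$ associated with $\eta_0$ is $-r^3QQ'$, which is at least $2cr^4$ on $[0,R]$ for some $c>0$. By invariance $\nabla\eta(0)=0$, so $|\nabla(\eta-\eta_0)|\le o(1)|x|$ on $B_R$. Hence, for large $\lambda$,
\begin{equation}\label{A1}
A(r,\theta)\ge cr^4\qquad(0\le r\le R).
\end{equation}

\emph{Large radii.} On $\{|x|\ge R\}$ we have $L_\lambda(\psi-\varepsilon w)=-w+2\varepsilon w^3<0$. On $\{|x|=R\}$ we have $\psi-\varepsilon w<0$ by (\ref{R}). The maximum principle gives $\eta<0$ for $|x|\ge R$. Thus
\begin{equation}\label{A2}
A(r,\theta)>A_\infty(\theta):=2\int_0^\infty s\,\eta\,ds\qquad(r\ge R).
\end{equation}
Here $\int_0^{2\pi}A_\infty\,d\theta=0$. Moreover $\sup|A_\infty|\to0$, by the exponential bounds and $\int_0^\infty s\,\eta_0\,ds=0$.

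\emph{Convexity.} Let $\Theta=\{r_K>R\}$ and $\Theta'=\{R/2\le r_K\le R\}$. We claim that
\begin{equation}\label{geo}
\min\{|\Theta|,|\Theta^c|\}\le2\pi|\Theta'| .
\end{equation}
Let $d=\min r_K$. If $d\ge R/2$, then $\Theta'=\Theta^c$. So assume that $d<R/2$ and $\Theta\ne\emptyset$. The set $K$ lies in a half-plane $\{x\cdot e\le d\}$ with $|e|=1$, and in its images under all powers of $\sigma$. If $\sigma\ne-I$, every direction is within an angle $\pi/3$ of some $\sigma^ne$. Then $K\subset\overline B_{2d}$, contrary to $\Theta\ne\emptyset$.

Hence $\sigma=-I$ and $K\subset\{|x\cdot e|\le d\}$. It follows that $|\Theta|\le4\arcsin(d/R)\le2\pi d/R$. On the other hand, $K\supset B_d$, so the gauge $1/r_K$ is $1/d$-Lipschitz in $\theta$. It takes values below $1/R$ and above $2/R$. Thus $|\Theta'|\ge d/R$, and (\ref{geo}) follows.

Since $A_\infty$ has mean zero, (\ref{geo}) gives $|\int_\Theta A_\infty|\le2\pi|\Theta'|\sup|A_\infty|$. Together with (\ref{A1}) and (\ref{A2}), this yields
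\[
\int_0^{2\pi}A(r_K,\theta)\,d\theta\ \ge\ c\int_{\Theta^c}r_K^4\,d\theta+\int_\Theta A_\infty\,d\theta\ \ge\ \frac c2\int_{\Theta^c}r_K^4\,d\theta\ \ge\ 0
\]
as soon as $2\pi\sup|A_\infty|\le\frac c2(R/2)^4$. This condition does not involve $K$. The first inequality is strict if $\Theta\ne\emptyset$, and the last is strict otherwise. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{thm3}.} Part (i) is contained in Lemma \ref{br}. By Lemma \ref{blow}, $M=\|w\|_2^2\to a^*$.

Multiply (\ref{GP}) by $\zeta(x/n)\,x\cdot\nabla u_\lambda$, where $\zeta$ is a radial nonincreasing cut-off, and let $n\to\infty$. The potential term converges monotonically, since $Vm_\lambda\ge0$. We obtain a Pohozaev identity with no derivative of $V$:
\[
\mathcal E(\lambda):=\int_{\R^2}Vm_\lambda\,dx=\frac1{2M}\int_{\R^2}u_\lambda^4\,dx-\lambda .
\]
Testing the equation for $\partial_\lambda u_\lambda$ with $u_\lambda$ gives $\frac d{d\lambda}\int u_\lambda^4=2M$. Therefore
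\begin{equation}\label{E}
\mathcal E'(\lambda)=-\frac{M'(\lambda)}{2M^2}\int_{\R^2}u_\lambda^4\,dx .
\end{equation}
On the other hand, the layer cake formula gives
\[
\mathcal E(\lambda)=\int_0^\infty\Big(1-\int_{K_r}m_\lambda\,dx\Big)dr .
\]
The integrand does not depend on $\lambda$ if $K_r$ has empty interior. Otherwise it has negative $\lambda$-derivative on a half-line $(\lambda_0,\infty)$ independent of $r$, by Lemma \ref{mono}. Fatou's lemma, applied to difference quotients, gives $\mathcal E'<0$ there. By (\ref{E}), $M'>0$, which proves (ii).

Finally, let $u_a\ge0$ be any minimizer of (\ref{ea}). Its multiplier satisfies $\mu_a\to-\infty$ as $a\nearrow a^*$, whichever minimizers are chosen; see \cite[Section 3]{GWZZ}, applied to $V-\min V$. So for $a$ close to $a^*$ we have $\sqrt a\,u_a=u_\lambda$ for some $\lambda>\lambda_0$ with $M(\lambda)=a$. By (ii), there is only one such $\lambda$. This proves (iii). \qed

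\end{document}
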